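\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bfa}{\mathbf a}
\newcommand{\bfd}{\mathbf d}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bfh}{\mathbf h}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bft}{\mathbf t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\oneP}{\mathbf 1_{\mathcal P}}
\DeclareMathOperator{\Ein}{Ein}

\title{Positive density for consecutive runs of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the residue classes of consecutive primes. We prove that at least two of any three consecutive moduli $q$, and all prime moduli with at most one exception, have the following property. For all reduced classes $a_1,a_2$ mod $q$ and all $r_1,r_2\ge1$, a positive upper density of primes start a string of consecutive primes of which the first $r_1$ are $a_1$ mod $q$ and the next $r_2$ are $a_2$ mod $q$. For these moduli, this carries a theorem of Kimmel and Kuperberg over from sums of two squares to primes. We also treat longer concatenations of runs. Finally, we show that for more than a quarter of all moduli, every tuple of reduced classes is a subsequence of a pattern of positive upper density.
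\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $p_n$ be the $n$th prime. By the prime number theorem for arithmetic progressions, each reduced class modulo $q$ receives a proportion $1/\phi(q)$ of the $p_n$. That theorem does not relate the class of one prime to the class of the next. For a tuple $\bfa=[a_1,\dots,a_m]$ of reduced classes mod $q$, write
\[
\pi(x;q,\bfa):=\#\{p_n\le x:\ p_{n+i-1}\equiv a_i \bmod q\ \text{ for }1\le i\le m\}.
\]
It is conjectured that $\pi(x;q,\bfa)\sim\pi(x)/\phi(q)^m$, with lower-order terms predicted by Lemke Oliver and Soundararajan \cite{LOS}. We call $\bfa$ \emph{frequent} mod $q$ if
\[
\limsup_{x\to\infty}\frac{\pi(x;q,\bfa)}{\pi(x)}>0.
\]
We write $[a_1^{(r_1)},\dots,a_s^{(r_s)}]$ for the tuple made of $r_1$ copies of $a_1$, then $r_2$ copies of $a_2$, and so on.

Constant tuples are the best understood. Shiu \cite{Shiu} proved that each of them occurs infinitely often, and Banks, Freiberg and Turnage-Butterbaugh \cite{BFT} gave a second proof using the Maynard--Tao sieve \cite{May1}. Maynard \cite{May2} then showed that $\pi(x;q,[a^{(r)}])\gg\pi(x)$.

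For non-constant tuples, even length two is open. If $\phi(q)=2$, Dirichlet's theorem forces both non-constant pairs to occur infinitely often, but it gives no positive density. If $\phi(q)>2$, no specified non-constant pair is known to occur infinitely often. Lau \cite{Lau} has bounded the number of patterns that occur. For instance, if $q$ is squarefree and $\phi(q)\ge64$, he shows that at least $\phi(q)(\phi(q)-1)/2016$ pairs occur infinitely often.

Kimmel and Kuperberg \cite{KK1,KK2} took up the corresponding question for sums of two squares. In \cite{KK2} they proved that, for odd squarefree $q$, every tuple $[a_1^{(r_1)},a_2^{(r_2)}]$ of reduced classes has positive density in that sequence. Our main result gives such tuples among the primes, for most moduli.

\begin{theorem}\label{thm:main}
Call $q$ \emph{exceptional} if some tuple $[a_1^{(r_1)},a_2^{(r_2)}]$ of reduced classes is not frequent mod $q$. Then any two exceptional moduli have greatest common divisor at least $3$. In particular:
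\begin{enumerate}[(i)]
\item of any three consecutive positive integers, at most one is exceptional;
\item at most one prime is exceptional;
\item there is an integer $q_0\ge1$ such that no $q$ coprime to $q_0$ is exceptional.
\end{enumerate}
\end{theorem}

Thus, for at least two thirds of all moduli, all $\phi(q)^2$ pairs and all concatenations of two constant tuples are frequent. This holds for at least one of $q=3$ and $q=4$. Likewise, either all sixteen pairs of last digits are frequent in base $10$, or all possible pairs of last digits are frequent in every base not divisible by $5$.

Theorem \ref{thm:main} follows from a bound which holds for every large $x$ and is uniform in the moduli.

\begin{theorem}\label{thm:uniform}
For each $r\ge1$ there is a constant $C$ such that the following holds for $x$ large in terms of $r$. Suppose that $(q,q')\le2$ and $qq'\le(\log x)^{9/10}$. Let $a_1,a_2$ be reduced classes mod $q$, and let $b_1,b_2$ be reduced classes mod $q'$. Then
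\[
\pi\bigl(x;q,[a_1^{(r)},a_2^{(r)}]\bigr)+\pi\bigl(x;q',[b_1^{(r)},b_2^{(r)}]\bigr)\gg_r\frac{\pi(x)}{(qq')^{C}}.
\]
\end{theorem}

The same proof shows that, for every primitive quadratic character $\chi$ with at most one exception, $\chi(p_n)\ne\chi(p_{n+1})$ for a set of $n$ of positive upper density.

We can also concatenate more than two runs. Call $q$ \emph{$s$-regular} if, for all reduced classes $a_1,\dots,a_s$ and all $r\ge1$, there are $r_1,\dots,r_s\ge r$ such that $[a_1^{(r_1)},\dots,a_s^{(r_s)}]$ is frequent mod $q$.

\begin{theorem}\label{thm:regular}
Suppose that $(q_i,q_j)\le2$ for $1\le i<j\le J$, and that for each $j$ the modulus $q_j$ is not $s_j$-regular. Then
\[
\prod_{j=1}^J\Bigl(1-\frac1{s_j}\Bigr)>\frac14.
\]
In particular, fewer than $s\log4$ primes fail to be $s$-regular, and the primes $q$ which are not $q$-regular satisfy $\sum1/q\le\log4$.
\end{theorem}

If other primes may be interspersed, then a single modulus can accommodate tuples of all lengths. Call $q$ \emph{universal} if every tuple of reduced classes mod $q$ is a subsequence of a frequent tuple.

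\begin{theorem}\label{thm:universal}
The universal moduli have a logarithmic density, and it is greater than $1/4$. The primes $q$ which are not universal satisfy $\sum1/q<\log4$.
\end{theorem}

\begin{remark}
These results fall short of the full conjecture. They do not identify any particular $q\ge3$ as non-exceptional, for a fixed modulus they give upper rather than lower density, and they do not prescribe the lengths of interior runs.

We expect that the proportion $2/3$ is the limit of arguments of this kind, for the following heuristic reason. About the primes being counted, we use only the Bombieri--Vinogradov theorem and the absence of prime factors below $x^{1/5}$. Integers of size $x$ without such factors are more than twice as numerous as primes. One can therefore imitate the primes by choosing among these integers at random, using just one random reduced class mod $3$ in each interval of length $(\log x)^2$. In this model every multiple of $3$ is exceptional.
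\end{remark}

The argument of \cite{KK2} divides a tuple of shifts into bins and finds a sum of two squares in every bin. It relies on asymptotic formulas for two-point correlations, which are unavailable for primes. Banks, Freiberg and Maynard \cite{BFM} and Pintz \cite{Pintz} showed that an upper bound for prime pairs still produces primes in a fixed proportion of the bins. Merikoski \cite{Mer} used Chen's sieve \cite{Chen} to raise this proportion above $1/4$. One cannot choose the bins that contain the primes. Our main observation is that, with two moduli, four bins can be arranged so that \emph{any} two of them yield one of the two desired patterns. Theorem \ref{thm:regular} replaces the four bins by the leaves of a tree, and Theorem \ref{thm:universal} uses an inequality of Rogers on unions of progressions.

We need a version of Merikoski's result with positive density, long runs and arbitrary moduli. We prove it from standard sieve estimates, averaging over tuples as in \cite{May2} and \cite{KK2}. A limiting case of Chen's method allows us to pass $1/4$ without numerical computation.

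Section \ref{sec:main} states the sieve estimates and deduces the theorems from them. The estimates are proved in Section \ref{sec:sieve}. Section \ref{sec:singular} contains two bounds for singular series that are used in both of those sections.

\section{Statement of sieve results and proofs of the main theorems}\label{sec:main}

\subsection{Sieve setup}

All four theorems will be derived from the following statement.

\begin{theorem}\label{thm:runs}
There is an absolute constant $\alpha>1/4$ with the following property. For all $M,r\ge1$ there is an integer $K$ such that the following holds for $x$ large in terms of $M$ and $r$. Let $Q\le(\log x)^{9/10}$, and let $c_1,\dots,c_M$ be reduced classes mod $Q$, not necessarily distinct. Then there are $\gg_{M,r}Q^{-K}\pi(x)$ pairwise disjoint strings of consecutive primes up to $x$, each of length at most $K$, whose patterns mod $Q$ have the form
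\begin{equation}\label{eq:shape}
[c_1^{(r_1)},\dots,c_M^{(r_M)}],\qquad r_j\ge0,\qquad \#\{j:r_j\ge r\}\ge\alpha M.
\end{equation}
\end{theorem}

To produce such strings we take $n\equiv0\bmod Q$ and shifts $h_1<\dots<h_K$, divided in order into $M$ bins of equal size. The shifts in the $j$th bin are $c_j$ mod $Q$. We weight $n$ so that each bin has a large expected number of prime values $n+h_i$. A second moment bound shows that each bin contains at least $r$ primes with probability greater than $1/4$. If the shifts are at most a small multiple of $\log x$, then other primes rarely intervene, and there are enough tuples to give a positive density.

\subsection{Conventions and notation}

The letter $p$ denotes a prime, $\oneP$ is the indicator function of the primes, $P^-(n)$ is the least prime factor of $n$, and $\gamma$ is Euler's constant. For tuples of positive integers we write $d=\prod_i d_i$ and $[\bfd,\bfe]=\prod_i[d_i,e_i]$.

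Let $Q\le\log x$, and let $\bfh=(h_1,\dots,h_K)$ consist of distinct integers in $[1,\log x]$. Let $\nu_p$ be the number of classes mod $p$ that contain some $h_i$. We call $\bfh$ \emph{admissible} if $(h_i,Q)=1$ for all $i$ and $\nu_p<p$ for all $p$. In this case we put
\[
\mathfrak S(\bfh)=\Bigl(\frac{Q}{\phi(Q)}\Bigr)^{K}\prod_{p\nmid Q}\Bigl(1-\frac{\nu_p}{p}\Bigr)\Bigl(1-\frac1p\Bigr)^{-K},
\qquad
T=T(\bfh)=\frac{\mathfrak S(\bfh)\,x}{Q(\log x)^K}.
\]
For a small parameter $\rho>0$, define
\[
\cR=\cR(\bfh)=\{x<n\le2x:\ Q\mid n,\ \ P^-(n+h_i)\ge x^\rho\text{ for all }i\}.
\]

We always take $x$ large in terms of the fixed parameters, and all estimates are uniform in $Q$ and $\bfh$. From now on, $o(1)$ denotes a quantity $\mathcal E$ such that
\[
\lim_{\rho\to0}\ \limsup_{x\to\infty}\ \sup_{Q,\bfh}|\mathcal E|=0,
\]
the other parameters being held fixed.

\subsection{Statement of the main sieve theorem}

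\begin{theorem}\label{thm:sieve}
There are absolute constants $1<A<4$ and $0<\delta\le1/100$ for which the following holds. Given $\Lambda_0>0$, there is $\Lambda\ge\Lambda_0$, and for every large $K$ there are positive numbers $I_0,I_1,I_2$, with
\begin{equation}\label{eq:Ilimit}
\lim_{K\to\infty}K^mI_m=\Lambda^m\qquad(m=0,1,2).
\end{equation}
For every such $K$, every $0<\rho\le\delta$ and every admissible $\bfh$, there are weights $0\le w_n\ll1$, supported on $\cR$, with the following properties.
\begin{enumerate}[a)]
\item We have
\[
S_1:=\sum_nw_n=(I_0+o(1))T.
\]
\item For each $i$,
\[
S_2^{(i)}:=\sum_n\oneP(n+h_i)w_n=(I_1+o(1))T.
\]
\item For $i\ne j$,
\[
S_3^{(i,j)}:=\sum_n\oneP(n+h_i)\oneP(n+h_j)w_n\le(AI_2+o(1))T.
\]
\item If $\max_ih_i\le H\le\log x$, then
\[
S_4:=\sum_{\substack{1\le h\le H\\ h\ne h_1,\dots,h_K}}\ \sum_{n:\,P^-(n+h)\ge x^\rho}w_n\ll\frac{QH}{\phi(Q)\log x}\,T.
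\]
\end{enumerate}
The implied constants depend only on $\Lambda_0$, $K$ and $\rho$.
\end{theorem}

The proof occupies Section \ref{sec:sieve}. We assume the theorem for the rest of this section.

\subsection{Proof of Theorem \ref{thm:runs}}

After replacing $x$ by $3x$, it suffices to find the strings in $(x,3x]$ when $Q\le(\log3x)^{9/10}$. Put
\[
\alpha=\frac12\Bigl(\frac14+\frac1A\Bigr),\qquad\varepsilon=\frac13\Bigl(\frac1A-\alpha\Bigr),
\]
so that $\alpha>1/4$ and $\varepsilon>0$. Choose $\sigma_0>r$ such that
\begin{equation}\label{eq:sigma}
\frac{(\sigma-r)^2}{A\sigma^2+\sigma}>\alpha+2\varepsilon\qquad\text{for all }\sigma\ge\sigma_0.
\end{equation}
We apply Theorem \ref{thm:sieve} with $\Lambda_0=M\sigma_0$ and $K=Mk$, and we set $\sigma=\Lambda/M$. The bins are $B_j=\{(j-1)k+1,\dots,jk\}$ for $1\le j\le M$.

Fix an admissible $\bfh$, and choose $n$ at random with probability $w_n/S_1$. Let $Y_j$ be the number of $i\in B_j$ for which $n+h_i$ is prime. By a), b) and c),
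\[
\mathbb EY_j=\frac{kI_1}{I_0}+o(1),\qquad
\mathbb EY_j^2\le\frac{Ak^2I_2+kI_1}{I_0}+o(1).
\]
By \eqref{eq:Ilimit}, the two main terms tend to $\sigma$ and $A\sigma^2+\sigma$ as $k\to\infty$. The Cauchy--Schwarz inequality gives
\[
\mathbb EY_j-r\le\mathbb E\bigl[Y_j\one_{Y_j\ge r}\bigr]\le\bigl(\mathbb EY_j^2\cdot\mathbb P(Y_j\ge r)\bigr)^{1/2}.
\]
In view of \eqref{eq:sigma}, we can fix $k$ large, and then $\rho$ small, so that $\mathbb P(Y_j\ge r)\ge\alpha+2\varepsilon$ for all $j$ and all large $x$. These choices depend only on $M$ and $r$. The proportion of $j$ with $Y_j\ge r$ is at most $1$ and has expectation at least $\alpha+2\varepsilon$. Hence, with probability at least $2\varepsilon$,
\begin{equation}\label{eq:full}
\#\{j:Y_j\ge r\}\ge\alpha M.
\end{equation}

Now let $H=\eta\,\phi(Q)Q^{-1}\log x$, and suppose that every $h_i\le H$. By a) and d), we can fix $\eta=\eta(M,r)\le1$ so small that $S_4\le\varepsilon S_1$. Call $n\in\cR$ \emph{good for $\bfh$} if \eqref{eq:full} holds and
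\begin{equation}\label{eq:exact}
\{1\le h\le H:\ P^-(n+h)\ge x^\rho\}=\{h_1,\dots,h_K\}.
\end{equation}
The good $n$ have total weight at least $\varepsilon S_1\gg T$. Since $w_n\ll1$, Lemma \ref{lem:Slower} shows that their number is
\begin{equation}\label{eq:goodcount}
\gg T\gg\frac xQ\Bigl(\frac{Q}{\phi(Q)\log x}\Bigr)^K\gg\frac{x}{QH^K}.
\end{equation}
Here and in the rest of this proof, implied constants depend only on $M$ and $r$.

We sum \eqref{eq:goodcount} over the tuples $\bfh$ such that, for all $j$ and all $i\in B_j$,
\[
\frac{(i-1)H}{K}<h_i\le\frac{iH}{K},\qquad h_i\equiv c_j\bmod Q,\qquad h_i\equiv0\bmod\prod_{p\le K,\ p\nmid Q}p.
\]
These tuples are admissible. Indeed, they omit the class $0$ when $p\mid Q$, they occupy a single class when $p\le K$ and $p\nmid Q$, and $\nu_p\le K<p$ otherwise. Since $H/Q\to\infty$, there are $\gg(H/Q)^K$ of them. By \eqref{eq:exact}, no $n$ is good for two of these tuples. So $\gg x/Q^{K+1}$ distinct multiples $n$ of $Q$ are good for some tuple.

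For such an $n$, every prime in $(n,n+H]$ is one of the $n+h_i$. The primes in this interval therefore form a string of at most $K$ consecutive primes, with pattern $[c_1^{(Y_1)},\dots,c_M^{(Y_M)}]$. By \eqref{eq:full}, this pattern has the form \eqref{eq:shape}. Each of the intervals meets $O(H/Q)$ of the others, so we can select
\[
\gg\frac{x}{Q^KH}\gg Q^{-K}\pi(3x)
\]
that are pairwise disjoint. \qed

\medskip
There are only finitely many vectors $(r_1,\dots,r_M)$ with sum at most $K$. The pigeonhole principle thus gives the following consequence for fixed $Q$.

\begin{corollary}\label{cor:frequent}
For any reduced classes $c_1,\dots,c_M$ mod $Q$ and any $r\ge1$, some tuple of the form \eqref{eq:shape} is frequent mod $Q$.
\end{corollary}

\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:uniform} and \ref{thm:regular}}

We use two simple facts. A block of adjacent entries of a frequent tuple is frequent. Also, a tuple that is frequent mod $Q$ is frequent modulo each divisor of $Q$.

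\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $Q=[q,q']$. Since $(q,q')\le2$, every reduced class mod $q$ is compatible with every reduced class mod $q'$. So there are reduced classes $c_1,\dots,c_4$ mod $Q$ with the following reductions:
\[
\begin{array}{c|cccc}
 & c_1&c_2&c_3&c_4\\ \hline
\text{mod } q & a_1&a_1&a_2&a_2\\
\text{mod } q' & b_1&b_2&b_1&b_2
\end{array}
\]
Apply Theorem \ref{thm:runs} with $M=4$. Since $4\alpha>1$, each string that it provides has two indices $j$ with $r_j\ge r$. If these indices are $\{1,2\}$ or $\{3,4\}$, then the string contains the block $[b_1^{(r)},b_2^{(r)}]$ mod $q'$. Otherwise $r_1+r_2\ge r$ and $r_3+r_4\ge r$, so the string contains the block $[a_1^{(r)},a_2^{(r)}]$ mod $q$. The strings are disjoint, and the theorem follows with $C=K$.
\end{proof}

If $\chi\ne\chi'$ are primitive quadratic characters, then $(\chi,\chi')$ takes all four values $(\pm1,\pm1)$ on the reduced classes to a common modulus. Using the values of $\chi$ and $\chi'$ as the two rows of the table proves the assertion about sign changes in the introduction.

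\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $q$ and $q'$ are exceptional. For large enough $r$, there are then tuples $[a_1^{(r)},a_2^{(r)}]$ mod $q$ and $[b_1^{(r)},b_2^{(r)}]$ mod $q'$, neither of which is frequent. Theorem \ref{thm:uniform} forces $(q,q')\ge3$. Parts (i) and (ii) follow at once. For (iii), let $q_0$ be any exceptional modulus, or $q_0=1$ if there is none.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
For each $j$, choose classes $a_{j,1},\dots,a_{j,s_j}$ mod $q_j$ and a value of $r$ which show that $q_j$ is not $s_j$-regular. By taking the largest of these values, we may use the same $r$ for all $j$. Let $Q=[q_1,\dots,q_J]$. For each $\mathbf i=(i_1,\dots,i_J)$ with $1\le i_j\le s_j$, let $c_{\mathbf i}$ be the reduced class mod $Q$ with
\[
c_{\mathbf i}\equiv a_{j,i_j}\bmod q_j\qquad(1\le j\le J).
\]
It exists because the congruences are pairwise compatible. List the $c_{\mathbf i}$ in lexicographic order and apply Corollary \ref{cor:frequent}. We obtain a frequent tuple for which the set $\mathcal F=\{\mathbf i:r_{\mathbf i}\ge r\}$ has at least $\alpha\prod_js_j$ elements.

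Fix $j$ and a prefix $(i_1,\dots,i_{j-1})$. Suppose that for every $i\le s_j$ some element of $\mathcal F$ begins with $(i_1,\dots,i_{j-1},i)$. The runs whose indices have the given prefix are adjacent, so together they form a frequent tuple. Modulo $q_j$ this tuple is $[a_{j,1}^{(t_1)},\dots,a_{j,s_j}^{(t_{s_j})}]$ with every $t_i\ge r$, contrary to our choice.

Thus each prefix of length $j-1$ has at most $s_j-1$ continuations to length $j$ among the elements of $\mathcal F$. It follows that $|\mathcal F|\le\prod_j(s_j-1)$, and so $\prod_j(1-1/s_j)\ge\alpha>1/4$. The final assertions follow from $1-t\le e^{-t}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:universal}}

For a finite set $\mathcal B$ of positive integers, let $\Delta(\mathcal B)$ be the density of the integers with no divisor in $\mathcal B$. The next lemma is a version of Rogers's inequality \cite[Chapter V]{HR} for reduced classes.

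\begin{lemma}\label{lem:rogers}
Let $\mathcal B$ be a set of divisors of $Q$, and for each $q\in\mathcal B$ let $a_q$ be a reduced class mod $q$. The proportion of reduced classes $c$ mod $Q$ with $c\not\equiv a_q\bmod q$ for all $q\in\mathcal B$ is at most $\Delta(\mathcal B)$.
\end{lemma}

\begin{proof}
Let $c$ be a uniformly random reduced class mod $Q$, and let $c'$ be an independent, uniformly random class mod $Q$. Their components at the primes $p\mid Q$ are all independent. The event $c\equiv a_q\bmod q$ is the intersection over $p$ of the events $c\equiv a_q\bmod p^{v_p(q)}$, where $v_p$ is the $p$-adic valuation. One prime at a time, and simultaneously for all $q$, we replace these events by $c'\equiv0\bmod p^{v_p(q)}$.

No step increases the probability of the union over $q\in\mathcal B$. To see this, condition on the components at the primes other than $p$, and consider those $q$ whose conditions at the other primes hold. If there are none, nothing changes. Otherwise let $v$ be the least of their valuations $v_p(q)$. The conditional probability of the union is at least $1/\phi(p^v)$ before the replacement, and exactly $1/p^v$ after it.

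When all the replacements have been made, the union has probability $1-\Delta(\mathcal B)$.
\end{proof}

Let $\mathcal B$ be a finite set of moduli that are not universal, and let $Q$ be their least common multiple. For $q\in\mathcal B$, let $\bfa_q$ be a tuple, of length $\ell_q$, that is not a subsequence of any frequent tuple mod $q$. Apply Corollary \ref{cor:frequent}, with $r=1$, to the list which runs $N$ times through the reduced classes mod $Q$. The resulting frequent tuple is a concatenation of $N$ segments, one for each pass through the classes. On average, a segment contains at least $\alpha\phi(Q)$ distinct classes.

If $\ell_q$ of the segments each contained all reduced classes mod $q$, we could form $\bfa_q$ by taking one entry from each. So all but at most $\sum_q\ell_q$ segments omit a reduced class modulo every $q\in\mathcal B$. By Lemma \ref{lem:rogers}, such a segment contains at most $\Delta(\mathcal B)\phi(Q)$ classes. Hence
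\[
\alpha\le\Delta(\mathcal B)+\frac1N\sum_{q\in\mathcal B}\ell_q,
\]
and letting $N\to\infty$ gives $\Delta(\mathcal B)\ge\alpha$.

A divisor of a universal modulus is universal, since tuples of reduced classes can be lifted. The universal moduli are therefore exactly the integers with no divisor in the set $\mathcal B^*$ of non-universal moduli. By the theorem of Davenport and Erd\H os \cite{DE}, such a set has a logarithmic density, equal to the infimum of $\Delta(\mathcal B)$ over finite $\mathcal B\subseteq\mathcal B^*$. This is at least $\alpha>1/4$. Taking $\mathcal B$ to consist of primes shows that the non-universal primes satisfy $\sum1/q\le\log(1/\alpha)<\log4$. \qed

\section{Proofs of sieve results}\label{sec:sieve}

In this section we prove Theorem \ref{thm:sieve}. For now $0<\delta\le1/100$ is arbitrary. It is fixed, together with $A$, at the end of Section \ref{subsec:S3}.

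\subsection{Sieve notation and setup}

Let $f\ge0$ be a smooth symmetric function with compact support in $\{\bft\in(0,\infty)^K:\sum_i t_i\le\delta\}$. For $m=0,1,2$ put
\[
I_m=\int\Bigl(\int f(\bft)\,dt_1\cdots dt_m\Bigr)^2dt_{m+1}\cdots dt_K.
\]
We choose $f$ of essentially product form, following \cite{May1}.

\begin{lemma}\label{lem:f}
Given $\Lambda_0>0$, there are $\Lambda\ge\Lambda_0$ and functions $f=f_K$ as above for which \eqref{eq:Ilimit} holds.
\end{lemma}

\begin{proof}
The function $b_0(t)=1/((t+2)\log(t+2))$ satisfies $\int_0^\infty b_0=\infty$ and $\int_0^\infty(1+t)b_0^2<\infty$. Rescale its argument, multiply by a smooth cutoff, and normalize. This gives a smooth $b\ge0$ with compact support in $(0,\infty)$ such that
\[
\int b^2=1,\qquad\int t\,b(t)^2\,dt<\frac\delta2,\qquad\Lambda:=\Bigl(\int b\Bigr)^2\ge\Lambda_0.
\]
Let $\psi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\delta/2]$ and to $0$ on $[\delta,\infty)$. Take $f(\bft)=\psi(\sum_it_i)\prod_iK^{1/2}b(Kt_i)$. Then
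\[
K^mI_m=\int\Bigl(\int\psi\Bigl(\frac{\tau_1+\dots+\tau_K}{K}\Bigr)\prod_{i\le m}b(\tau_i)\,d\tau_i\Bigr)^2\prod_{i>m}b(\tau_i)^2\,d\tau_i.
\]
Regard the $\tau_i$ with $i>m$ as independent random variables with density $b^2$. The squared inner integral is always at most $\Lambda^m$. By the weak law of large numbers, it equals $\Lambda^m$ with probability tending to $1$.
\end{proof}

Fix $K\ge3$ large enough that $I_0,I_1,I_2>0$, and let
\[
F(\bft)=\int_{t_1}^\infty\!\!\cdots\int_{t_K}^\infty f.
\]
On $[0,\infty)^K$ the function $F$ vanishes unless $\sum_i t_i\le\delta$, and it agrees there with a function in $C_c^\infty(\mathbb R^K)$. Our weights are
\[
w_n=\one_{\cR}(n)\Bigl(\sum_{d_i\mid n+h_i\ \forall i}\lambda_{\bfd}\Bigr)^2,\qquad
\lambda_{\bfd}=\lambda_{\bfd}(F)=\Bigl(\prod_i\mu(d_i)\Bigr)F\Bigl(\frac{\log d_1}{\log x},\dots,\frac{\log d_K}{\log x}\Bigr).
\]
Thus $\lambda_{\bfd}$ is bounded and vanishes unless $d\le x^\delta$. For $n\in\cR$, each $n+h_i$ has at most $2/\rho$ prime factors. Hence $w_n\ll1$, as claimed in Theorem \ref{thm:sieve}.

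Let $\cD$ be the set of squarefree positive integers with no prime factor below $x^\rho$, and put
\[
\kappa=e^{-\gamma}/\rho.
\]
Only $\bfd\in\cD^K$ contribute to $w_n$. By Mertens' theorem, $\prod_{p<x^\rho}(1-1/p)\sim\kappa/\log x$ as $x\to\infty$.

\subsection{An auxiliary lemma for sieve weights}

The following evaluation uses the Fourier method of \cite[Lemma 4.1]{Poly}.

\begin{lemma}\label{lem:divisor}
For a fixed real-valued $G\in C_c^\infty(\mathbb R^\ell)$,
\[
\kappa^\ell\sum_{\bfd,\bfe\in\cD^\ell}\frac{\lambda_{\bfd}(G)\lambda_{\bfe}(G)}{[\bfd,\bfe]}
=\int_{[0,\infty)^\ell}(\partial_1\cdots\partial_\ell G)^2+o(1).
\]
\end{lemma}

\begin{proof}
By Fourier inversion there is a Schwartz function $\widetilde G$ such that
\[
G(\bft)=\int_{\mathbb R^\ell}\widetilde G(\xi)\prod_je^{-s_jt_j}\,d\xi,\qquad s_j=1+i\xi_j.
\]
The left-hand side of the lemma is then
\begin{equation}\label{eq:fourier}
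\iint\widetilde G(\xi)\widetilde G(\xi')\prod_{j=1}^\ell\kappa Z_x(s_j,s_j')\,d\xi\,d\xi',
\end{equation}
where
\[
Z_x(s,s')=\prod_{p\ge x^\rho}\bigl(1-p^{-1-s/\log x}-p^{-1-s'/\log x}+p^{-1-(s+s')/\log x}\bigr).
\]
For fixed $\rho$ this product is bounded uniformly in $x,\xi,\xi'$. For fixed $s$ with $\Re s\ge1$, Mertens' theorem gives
\[
\lim_{x\to\infty}\sum_{p\ge x^\rho}p^{-1-s/\log x}=\int_\rho^\infty e^{-st}\frac{dt}t=-\gamma-\log(\rho s)+\Ein(\rho s),
\]
where $\Ein(w)=\int_0^1(1-e^{-wt})\,dt/t$. Therefore
\[
\lim_{x\to\infty}\kappa Z_x(s,s')=\frac{ss'}{s+s'}\exp\bigl(\Ein(\rho s+\rho s')-\Ein(\rho s)-\Ein(\rho s')\bigr).
\]
For $\Re w\ge0$ we have $|\Ein(w)|\le2+2\log(1+|w|)$. So the exponential is $O((|s|+|s'|)^6)$ uniformly for $\rho\le1$, and it tends to $1$ as $\rho\to0$. By dominated convergence, first in $x$ and then in $\rho$, \eqref{eq:fourier} equals
\[
\iint\widetilde G(\xi)\widetilde G(\xi')\prod_j\frac{s_js_j'}{s_j+s_j'}\,d\xi\,d\xi'+o(1).
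\]
The lemma follows on writing $1/(s+s')=\int_0^\infty e^{-(s+s')t}dt$ and changing the order of integration.
\end{proof}

We will apply this with $G$ obtained from $F$ by setting $m$ of its variables equal to $0$, where $m\le2$. By the symmetry of $f$, the integral on the right is then $I_m$.

\subsection{Auxiliary lemmas for sifted sets}

We recall two standard sieve estimates. Consider a finite sequence of integers with nonnegative weights, and a set of primes below $z$. For squarefree $d$ composed of these primes, write the total weight of the multiples of $d$ as $g(d)X+R_d$, where $g\ge0$ is multiplicative. Let $S$ be the total weight of the terms divisible by none of the primes. Put $V=\prod_p(1-g(p))$ and $R(D)=\sum_{d\le D}|R_d|$.

The \emph{fundamental lemma} \cite[Theorem 18.11]{Kou} states that if $g(p)\le\min(B/p,1-1/B)$ for all $p$, then
\begin{equation}\label{eq:FL}
S=XV\bigl(1+O_B(s^{-s/2})\bigr)+O\bigl(R(z^s)\bigr)\qquad(s\ge1).
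\end{equation}
The \emph{linear sieve} \cite[Theorem 11.13 and Section 12.1]{FI} states that if $g(p)\le1/p$ for all $p$, then for $2\le s\le4$,
\begin{equation}\label{eq:LS}
XV\bigl(\Phi^-(s)-\epsilon_z\bigr)-R(z^s)\le S\le XV\bigl(\Phi^+(s)+\epsilon_z\bigr)+R(z^s).
\end{equation}
Here $\epsilon_z\to0$ uniformly as $z\to\infty$, and for $0\le t\le1$,
\begin{equation}\label{eq:Phi}
\Phi^-(2+t)=\frac{2e^\gamma\log(1+t)}{2+t},\qquad
\Phi^+(3+t)=\frac{2e^\gamma}{3+t}\Bigl(1+\int_0^t\frac{\log(1+\tau)}{2+\tau}\,d\tau\Bigr).
\end{equation}

Call a quantity \emph{negligible} if it is $o(1)\,C^{-1/\rho}T$ for every fixed $C\ge1$. An integer up to $x$ has at most $1/\rho$ prime factors $p\ge x^\rho$, so this definition absorbs all the divisor multiplicities that arise below.

For $\bfm\in\cD^K$, define $E(\bfm)$ by
\[
\#\{n\in\cR:\ m_l\mid n+h_l\ \forall l\}=\frac{\kappa^KT}{m}+E(\bfm).
\]
If $m_i=1$, define $E_i(\bfm)$ by
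\[
\#\{n\in\cR:\ n+h_i\text{ prime},\ m_l\mid n+h_l\ \forall l\}=\frac{\kappa^{K-1}T}{m}+E_i(\bfm).
\]

\begin{lemma}\label{lem:level}
The sums
\[
\sum_{\substack{\bfm\in\cD^K\\ m\le x^{9/10}}}|E(\bfm)|
\qquad\text{and}\qquad
\sum_{\substack{\bfm\in\cD^K,\ m_i=1\\ m\le x^{1/2-2\delta}}}|E_i(\bfm)|
\]
are negligible. Moreover, $|\cR|\ll_{K,\rho}T$ for each fixed $\rho\le\delta$.
\end{lemma}

\begin{proof}
We have $T\gg_Kx/(\log x)^{K+1}$ by Lemma \ref{lem:Slower}. Also
\begin{equation}\label{eq:harmonic}
\sum_{\bfm\in\cD^K,\ m\le x}\frac1m\le\prod_{x^\rho\le p\le x}\Bigl(1+\frac1p\Bigr)^K\ll_K\rho^{-K}.
\end{equation}
No prime $p\ge x^\rho$ divides a difference of two distinct shifts. So both counts vanish unless the $m_l$ are pairwise coprime. The tuples which are not pairwise coprime contribute $O_{K,\rho}(x^{-\rho})$ to \eqref{eq:harmonic}, and may therefore be ignored.

For the first count, the conditions $Q\mid n$ and $m_l\mid n+h_l$ define one class mod $Qm$. We sift the values $\prod_l(n+h_l)$ by the primes $p<x^\rho$ with $p\nmid Q$, noting that primes dividing $Q$ divide no $n+h_l$. Here $X=x/(Qm)$ and $g(p)=\nu_p/p$, so \eqref{eq:FL} applies with $B=K+1$ and $s=\delta/\rho$. Since $\nu_p=K$ for $p\ge x^\rho$, we have as $x\to\infty$
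\[
XV\sim\frac{x}{Qm}\,\mathfrak S(\bfh)\prod_{p<x^\rho}\Bigl(1-\frac1p\Bigr)^K\sim\frac{\kappa^KT}m.
\]
Each $R_d$ is bounded by the number $\prod_{p\mid d}\nu_p$ of classes involved, so $R(x^\delta)\ll x^{2\delta}$. The case $m=1$ proves the bound for $|\cR|$. Summing over $\bfm$ and using \eqref{eq:harmonic}, we get
\begin{equation}\label{eq:errsum}
\limsup_{x\to\infty}\ \sup_{Q,\bfh}\ \frac1T\sum_{m\le x^{9/10}}|E(\bfm)|\ll_K\rho^{-2K}(\delta/\rho)^{-\delta/(2\rho)}.
\end{equation}
As $\rho\to0$, the right-hand side tends to zero faster than $C^{-1/\rho}$ for every $C$.

For the second count, the prime $n+h_i$ lies in one reduced class mod $Qm$. For each $p<x^\rho$ with $p\nmid Q$, it must avoid the $\nu_p-1$ nonzero classes of the form $h_i-h_l$ mod $p$. We apply \eqref{eq:FL} with the same $B$ and $s$, and with
\[
X=\frac1{\phi(Q)\phi(m)}\int_x^{2x}\frac{dt}{\log t},\qquad g(p)=\frac{\nu_p-1}{p-1}\le\frac{\nu_p}p.
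\]
Since $1-g(p)=(1-\nu_p/p)(1-1/p)^{-1}$ and $\phi(m)\sim m$, we now have $XV\sim\kappa^{K-1}T/m$.

The remainders are errors in the count of primes in reduced classes to the moduli $Qmd\le x^{1/2-\delta}\log x$. Each modulus arises from $O_{K,\rho}(1)$ pairs $(\bfm,d)$, each with at most $\prod_{p\mid d}K$ classes. Translating the interval $(x,2x]$ by $h_i$ changes each count by $O(\log x)$. By the Bombieri--Vinogradov theorem, in its usual form with divisor weights, the remainders total $O_{K,\rho}(x/(\log x)^{K+2})$. Hence the second sum of the lemma also satisfies the bound in \eqref{eq:errsum}.
\end{proof}

\subsection{Estimating $S_1$ and $S_2^{(i)}$}

Expand the square in $w_n$, and apply Lemma \ref{lem:level} with $m_l=[d_l,e_l]$. Then $m\le x^{2\delta}$, and each $\bfm$ arises from at most $3^{1/\rho}$ pairs $(\bfd,\bfe)$. By Lemma \ref{lem:divisor},
\[
S_1=\kappa^KT\sum_{\bfd,\bfe\in\cD^K}\frac{\lambda_{\bfd}\lambda_{\bfe}}{[\bfd,\bfe]}+o(1)\,T=(I_0+o(1))T.
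\]
If $n+h_i$ is prime, then only the terms with $d_i=e_i=1$ contribute, because $n+h_i>x^\delta$. In the same way,
\[
S_2^{(i)}=\kappa^{K-1}T\sum_{\substack{\bfd,\bfe\in\cD^K\\ d_i=e_i=1}}\frac{\lambda_{\bfd}\lambda_{\bfe}}{[\bfd,\bfe]}+o(1)\,T=(I_1+o(1))T.
\]
This proves a) and b).

\subsection{Estimating $S_3^{(i,j)}$}\label{subsec:S3}

When $n+h_i$ and $n+h_j$ are both prime, $w_n$ equals
\[
w_n^*:=\one_{\cR}(n)\Bigl(\sum_{\substack{d_l\mid n+h_l\ \forall l\\ d_i=d_j=1}}\lambda_{\bfd}\Bigr)^2.
\]
Put $\theta=1/2-4\delta$ and
\[
W=\kappa^{K-2}T\sum_{\substack{\bfd,\bfe\in\cD^K\\ d_i=d_j=e_i=e_j=1}}\frac{\lambda_{\bfd}\lambda_{\bfe}}{[\bfd,\bfe]}.
\]
By Lemma \ref{lem:divisor}, $W=(I_2+o(1))T$. Expanding the square and applying Lemma \ref{lem:level}, we find that for $d,d'\in\cD$,
\begin{align}
\sum_{n:\,d\mid n+h_j}\oneP(n+h_i)w_n^*&=\frac{\kappa W}{d}+R_d,\label{eq:one}\\
\sum_{n:\,d\mid n+h_i,\ d'\mid n+h_j}w_n^*&=\frac{\kappa^2W}{dd'}+R_{d,d'},\label{eq:two}
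\end{align}
where $\sum_{d\le x^\theta}|R_d|$ and $\sum_{dd'\le x^{4/5}}|R_{d,d'}|$ are negligible.

Fix $0<u\le1/10$, and set
\[
\beta=\frac{\theta}{3+u},\qquad y=x^\beta,
\]
so that $1/10<\beta<1/6$. In the rest of this subsection, all implied constants are absolute. In particular, they do not depend on $u$, $\delta$, $K$ or $\rho$.

Let $\omega^*(m)$ be the number of primes in $[y,y^{1+u})$ that divide $m$. The expression $1-\frac12t+\frac12\binom t3$ equals $1$ at $t=0$ and is nonnegative at every integer $t\ge0$. So for $m>x$ we have the following inequality of Chen's type:
\[
\oneP(m)\le\one_{P^-(m)\ge y}\Bigl(1-\frac12\omega^*(m)+\frac12\binom{\omega^*(m)}3\Bigr).
\]
Consequently
\begin{equation}\label{eq:chen}
S_3^{(i,j)}\le U_0-\tfrac12U_1+\tfrac12U_3,\qquad
U_t:=\sum_{n:\,P^-(n+h_j)\ge y}\binom{\omega^*(n+h_j)}{t}\oneP(n+h_i)w_n^*.
\end{equation}
We will see that the first two terms give a saving of order $u^2$, whereas the third costs only $O(u^3)$.

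\medskip\noindent\emph{The sum $U_0$.}
We sift the values $n+h_j$, weighted by $\oneP(n+h_i)w_n^*$, by the primes in $[x^\rho,y)$. By \eqref{eq:one} we may take $X=\kappa W$ and $g(p)=1/p$. Then $V\to\rho/\beta$ as $x\to\infty$, so
\[
XV=\bigl(e^{-\gamma}/\beta+o(1)\bigr)W.
\]
Since $y^{3+u}=x^\theta$, the upper bound in \eqref{eq:LS} and \eqref{eq:Phi} give
\begin{equation}\label{eq:U0}
U_0\le\Bigl(\frac{e^{-\gamma}}{\beta}\Phi^+(3+u)+o(1)\Bigr)W=\frac2\theta\Bigl(1+\frac{u^2}4+O(u^3)+o(1)\Bigr)W.
\end{equation}

\medskip\noindent\emph{The sum $U_1$.}
For each prime $p=y^{1+t}$ with $0\le t<u$, restrict the same sequence to the terms with $p\mid n+h_j$. Apply the lower bound in \eqref{eq:LS} with $X=\kappa W/p$ and level $x^\theta/p=y^{2+u-t}$. The remainders are the $R_{pd}$ with $pd\le x^\theta$. Each occurs at most once, since $p$ is the largest prime factor of $pd$. Summing over $p$ by Mertens' theorem, we obtain
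\begin{equation}\label{eq:U1}
\begin{aligned}
U_1&\ge\Bigl(\frac{2(3+u)}{\theta}\int_0^u\frac{\log(1+u-t)}{(2+u-t)(1+t)}\,dt+o(1)\Bigr)W\\
&=\frac2\theta\Bigl(\frac{3u^2}4+O(u^3)+o(1)\Bigr)W.
\end{aligned}
\end{equation}

\medskip\noindent\emph{The sum $U_3$.}
Let $P$ be a product of three distinct primes from $[y,y^{1+u})$, so that $P\le x^{11/20}$. Its contribution to $U_3$ is at most the sum of $w_n^*$ over the $n$ with
\[
P\mid n+h_j,\qquad P^-\bigl((n+h_i)(n+h_j)\bigr)\ge x^{1/10}.
\]
We bound this by sifting $(n+h_i)(n+h_j)$ by the primes in $[x^\rho,x^{1/10})$. For squarefree $d$ composed of these primes, the condition $d\mid(n+h_i)(n+h_j)$ splits into the disjoint cases $d_1\mid n+h_i$, $d_2\mid n+h_j$, where $d_1d_2=d$. By \eqref{eq:two} we may therefore take $X=\kappa^2W/P$ and $g(p)=2/p$. Then $V\to(10\rho)^2$ as $x\to\infty$, so $XV\ll W/P$.

Apply \eqref{eq:FL} with $B=3$ and $s=2$. The remainders are the $R_{d_1,d_2P}$ with $d_1d_2P\le x^{3/4}$, and each occurs at most once as $P$ varies. Hence
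\begin{equation}\label{eq:U3}
U_3\ll\Bigl(\sum_{y\le p<y^{1+u}}\frac1p\Bigr)^3W+o(1)\,W\ll\bigl(u^3+o(1)\bigr)W.
\end{equation}

\medskip
Inserting \eqref{eq:U0}, \eqref{eq:U1} and \eqref{eq:U3} into \eqref{eq:chen} gives
\[
S_3^{(i,j)}\le\frac2\theta\Bigl(1-\frac{u^2}8+C_0u^3+o(1)\Bigr)I_2T,
\]
where $C_0$ is absolute. Fix $u$ so small that $C_0u\le1/16$. Then fix $\delta$ so small that
\[
A:=\frac{4}{1-8\delta}\Bigl(1-\frac{u^2}{16}\Bigr)<4.
\]
Both choices are absolute, and $A>1$. This proves c).

\subsection{Estimating $S_4$}

Let $\bfh'=(h_1,\dots,h_K,h)$. Since $w_n\ll1$, the inner sum in $S_4$ is $O(|\cR(\bfh')|)$. If $\bfh'$ is not admissible and $Q\mid n$, then some entry of $n+\bfh'$ has a prime factor at most $\max(Q,K+1)<x^\rho$. In that case $\cR(\bfh')$ is empty. If $\bfh'$ is admissible, then Lemma \ref{lem:level}, with $K+1$ in place of $K$, gives
\[
|\cR(\bfh')|\ll T(\bfh')=\frac{\mathfrak S(\bfh')}{\mathfrak S(\bfh)}\cdot\frac{T}{\log x}.
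\]
Summing over $h$ by Lemma \ref{lem:Sextra} proves d). The proof of Theorem \ref{thm:sieve} is complete.

\section{Singular series estimates}\label{sec:singular}

It remains to prove the two bounds for $\mathfrak S$ that were used above. Both hold for each individual tuple.

\subsection{A lower bound}

\begin{lemma}\label{lem:Slower}
Every admissible $K$-tuple satisfies $\mathfrak S(\bfh)\gg_K(Q/\phi(Q))^K$.
\end{lemma}

\begin{proof}
For $p\le2K$ the Euler factor is at least $1/p$. For $p>2K$ it is at least $(1-K/p)(1-1/p)^{-K}=\exp(O(K^2/p^2))$.
\end{proof}

\subsection{Averaging over an additional shift}

\begin{lemma}\label{lem:Sextra}
Let $\bfh$ be admissible, with $\max_ih_i\le H\le\log x$. Then
\[
\sum_{\substack{1\le h\le H\\ (\bfh,h)\text{ admissible}}}\frac{\mathfrak S(\bfh,h)}{\mathfrak S(\bfh)}\ll_K\frac{QH}{\phi(Q)}.
\]
\end{lemma}

\begin{proof}
Let $p\nmid Q$. If $p$ divides some $h-h_i$, then adjoining $h$ does not change $\nu_p$, and the Euler factor at $p$ is multiplied by $(1-1/p)^{-1}$. Otherwise it is multiplied by
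\[
\Bigl(1-\frac1{p-\nu_p}\Bigr)\Bigl(1-\frac1p\Bigr)^{-1}\le1.
\]
It follows that
\[
\frac{\mathfrak S(\bfh,h)}{\mathfrak S(\bfh)}\le\frac{Q}{\phi(Q)}\prod_{i=1}^K\frac{|h-h_i|}{\phi(|h-h_i|)}.
\]
By H\"older's inequality, the sum of the last product over $h$ is at most $2\sum_{m\le H}(m/\phi(m))^K$, which is $O_K(H)$.
\end{proof}

\end{document}
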